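\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{thmn}{Theorem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gh}{\widehat{G}}
\newcommand{\LG}{{}^L G}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\kb}{\overline{k}}
\newcommand{\rb}{\overline{\rho}}
\newcommand{\rss}{\overline{\rho}^{\mathrm{ss}}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\ve}{\varepsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

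\title[Strong linkage for crystalline representations]
{Strong linkage for crystalline representations\\
of ramified $p$-adic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a strong linkage principle for the reductions modulo $p$
of crystalline representations of an arbitrary $p$-adic field,
with values in a reductive group.
This extends a theorem of Bhatt, Gee and Kisin
from unramified fields to every ramification index,
and gives weight elimination in the weight part of Serre's conjecture
with no genericity hypothesis.
\end{abstract}

\maketitle

\section*{Introduction}
Fix a prime $p$ and a $p$-adic field $K$
with ramification index $e$ and residue degree $f$.
Let $\Gh$ be a pinned split connected reductive group,
with cocharacter lattice $X$ and Weyl group $W$.
Let $\LG =\Gh \rtimes \Gal (K'/K)$, where $K'/K$ is a finite
unramified extension whose Galois group acts by pinned automorphisms.
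The main example is $\LG =GL_n$.
If $p=2$, we assume that no coroot lies in $2X$;
this holds whenever the derived group of $\Gh$ is simply connected.

We consider a crystalline $L$-parameter
$\rho :G_K \to \LG (\overline{\Z}_p )$.
Its Hodge type is a family of dominant cocharacters $\mu_{\kappa}$
indexed by the set $\Sigma$ of embeddings of $K$.
We have $\Sigma =\Sigma_0 \sqcup \cdots \sqcup \Sigma_{f-1}$,
where the $e$ embeddings in $\Sigma_j$ induce
the $p^j$-th power map on the residue field.
The semisimplified reduction $\rss$ is tame, and its restriction
to inertia is one of the explicit homomorphisms $\tau (\nu ,w)$,
for $\nu \in X$ and $w \in W$, recalled below.
For instance, for $GL_n$ we have
$\tau (\nu ,1)=\bigoplus_i \omega_f ^{-\nu_i}$,
with $\omega_f$ a fundamental character of level $f$.

The local problem behind the weight part of Serre's conjecture
is to decide which $\tau (\nu ,w)$ are compatible with
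a given Hodge type (see \cite{GHS}).
For $e=1$, Bhatt, Gee and Kisin \cite{BGK} found a necessary condition,
valid for all Hodge types, in terms of the order $\uparrow$
of modular representation theory.
We obtain such a condition for every $e$.
Write $\nu^+$ for the dominant element of $W\nu$,
and $\leq$ for the dominance order.

\begin{thmn}
Let $\rho$ be crystalline of Hodge type
$(\mu_{\kappa})_{\kappa \in \Sigma}$, and let $S \subset \Sigma$
contain exactly one element of each $\Sigma_j$.
\begin{enumerate}
\item
There are $w \in W$ and $\nu_{\kappa} \in X$ such that
\[
 \rss |_{I_K} \cong
 \tau \Biggl( \sum_{j=0}^{f-1} p^j
 \sum_{\kappa \in \Sigma_j} \nu_{\kappa} ,\ w \Biggr) ,
\]
where $\nu_{\kappa}^+ \uparrow \mu_{\kappa}$ for $\kappa \in S$, and
$\nu_{\kappa}^+ \leq \mu_{\kappa}$ for $\kappa \notin S$.
\item
Let $\eta \in X$ pair to $1$ with every simple root.
Suppose that the Hodge type lifts a Serre weight
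$(\sigma_j )_{0 \leq j<f}$, that is,
$\mu_{\kappa} =\sigma_j +\eta$ for $\kappa \in S \cap \Sigma_j$ and
$\mu_{\kappa} =\eta$ for $\kappa \notin S$. Then
\[
 \rss |_{I_K} \cong
 \tau \Biggl( \sum_{j=0}^{f-1} p^j (\lambda_j +\delta_j ),\ w \Biggr)
\]
for some $w \in W$ and $\lambda_j ,\delta_j \in X$ with
$\lambda_j ^+ \uparrow \sigma_j +\eta$ and
$\delta_j ^+ \leq (e-1)\eta$.
\end{enumerate}
\end{thmn}

For $e=1$ this is the main theorem of \cite{BGK},
apart from our proviso at $p=2$.
Their proof rests on a $\mu_p$-equivariant structure
on mod $p$ Breuil--Kisin modules.
We do not use that structure, so we also get a new proof for $e=1$.

For $GL_2$, the weight $\lambda_j$ in (2) is conjugate to
$\sigma_j +\eta$, and we arrive at the recipe of Schein \cite{Sch},
for which elimination was proved by Gee, Liu and Savitt \cite{GLS}
when $p>2$.
For $GL_n$ and $e>1$, Le, Le Hung, Levin and Morra \cite{LLLM}
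gave a recipe in which the representation of highest weight
$(e-1)\eta$ already appears, and proved elimination
under genericity hypotheses.
These hypotheses force $p$ to be large compared with $e$ and $n$.
The Breuil--M\'ezard conjecture over ramified fields is studied in
\cite{Bar2} and \cite{PY}, within the range
$\sum_{\kappa \in \Sigma_j} \pair{\alpha}{\mu_{\kappa}} \leq p+e-1$
for all roots $\alpha$.
Our theorem puts no condition on $e$, on $\rb$ or on the Hodge type.
Part (2) eliminates modular weights in any global situation
where modular weights are known to give crystalline lifts.

For a fixed Serre weight, each $\lambda_j$ lies in one orbit of
the $p$-dilated affine Weyl group and in a bounded number of its alcoves.
So the number of inertial types allowed by (2) is bounded
independently of $p$.
The dominance order alone gives no such bound.
We do not prove a converse to (2);
already for $e=1$ that is part of \cite[Conjecture 1.6]{BGK}.

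Section 1 collects the facts we need on Breuil--Kisin modules,
semisimplifications and galleries.

The proof computes one invariant in two ways.
In section 2, we write the inverse of the Frobenius matrix
as a product with one factor for each embedding
(compare \cite{GLS} and \cite{BLL}),
and each factor as a gallery with integral coefficients.
Along the first gallery, an element of wild inertia defines
an integral operator, and we find its eigenvalues in characteristic zero.
This use of the Galois action goes back to \cite{GLS},
and the operator is a variant of the integral Sen operator of \cite{GaoL}.
In section 3, we reduce the galleries modulo $p$ and retract them
onto an apartment by an Iwasawa decomposition adapted to $\rb$.
Such decompositions are used for lattices in \'etale $\phi$-modules
in \cite{Ima} (rank two), \cite{CN} and \cite{BGK},
and with folded galleries in \cite{GauL} and \cite{GHKR}.
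Computing the eigenvalues again shows that the first gallery can fold
only along walls of the $p$-dilated affine Weyl group.
This wall-by-wall argument is analogous to Andersen's proof
of the strong linkage principle \cite{And}.

Section 4 deduces the theorem.

\subsection*{Notation}
The residue fields of $K$, $K'$ and $\overline{K}$ are
$k$, $k'$ and $\kb$, and $I_K \subset G_K$ is the inertia group.
We fix a uniformizer $\pi$ of $K$ and compatible roots $\pi^{1/p^m}$,
which generate a field $K_{\infty}$ over $K$.
We put $\Gamma =\Gal (K'/K)$, and $\vartheta \in \Gamma$ is
the arithmetic Frobenius.
An $L$-parameter is a continuous homomorphism from $G_K$ to points of $\LG$
that lifts the projection $G_K \to \Gamma$.

The coefficient field $L \subset \overline{K}$ is finite over $\mathbb{Q}_p$,
contains all conjugates of $K'$, and is enlarged when needed.
Its ring of integers is $\cO$, its residue field is $\F \subset \kb$,
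and $\rho$ takes values in $\LG (\cO )$.
For $0 \leq j<f$, we let $\Sigma_j$ be the set of embeddings $K' \to L$
that induce $c \mapsto c^{p^j}$ on $k'$.
Restriction identifies $\Sigma =\bigsqcup_j \Sigma_j$
with the set of embeddings of $K$.
The dominant cocharacter $\mu_{\kappa}$ is the Hodge--Tate cocharacter
of $\rho |_{G_{K'}}$ at $\kappa$.
As in \cite{BGK}, the cyclotomic character has weight $-1$.

The group $\Gh$, its Borel subgroup $B$ and its maximal torus $T$
are defined over $\Z$.
We put $X_{(p)} =X \otimes \Z_{(p)}$.
The order $\uparrow$ on $X$ is generated by the relations
\[
 \nu -m\alpha^{\vee} \uparrow \nu
 \quad \textrm{for a root } \alpha >0 \textrm{ and } m \geq 0
 \textrm{ with } m \equiv \pair{\alpha}{\nu} \bmod p .
\]
For $p \nmid m$, let $\omega^{1/m} :I_K \to \kb^{\times}$ send $\gamma$ to
the residue of $\gamma (\pi^{1/m})/\pi^{1/m}$.
By linearity we get $\omega^a :I_K \to T(\kb )$ for $a \in X_{(p)}$.
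This identifies $X_{(p)} /X$ with the group of continuous homomorphisms
$I_K \to T(\kb )$. We define
\[
 \tau (\nu ,w)=\omega^a , \quad
 a=\bigl( 1-p^f (w\vartheta )^{-1} \bigr)^{-1} \nu .
\]
Here $a \in X_{(p)}$, because $w\vartheta$ has finite order.
The sign $\cong$ means conjugacy under $\Gh (\kb )$.

\section{Preliminaries}
We begin with Breuil--Kisin modules.
Let $C$ be the completion of $\overline{K}$, and $C^{\flat}$ its tilt,
with valuation ring $\cO^{\flat}$ and maximal ideal $\fm$.
We identify $\cO^{\flat} /\fm$ with $\kb$ through $c \mapsto c^{\sharp}$,
and regard $\kb$ as a subfield of $C^{\flat}$.
The roots of $\pi$ define $\pi^{\flat} \in \cO^{\flat}$.
We embed $\fS =W(k')[[u]]$ in $\Ainf =W(\cO^{\flat})$ by $u=[\pi^{\flat}]$,
and write $u$ for $\pi^{\flat}$ as well.
The Eisenstein polynomial $E=E(u)$ of $\pi$ generates
the kernel of $\Ainf \to \cO_C$.
A subscript $\cO$ means $\otimes_{\Z_p} \cO$,
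and the Frobenius $\phi$ and the group $G_K$ act $\cO$-linearly.
Let $\ve$ be any generator of $\Z_p (1) \subset (\cO^{\flat})^{\times}$.

\begin{prop}\label{BK}
There is $Y \in \Gh \bigl( W(C^{\flat})_{\cO} \bigr)$
with the following properties.
\begin{enumerate}
\item
The element $b=Y^{-1} \phi (Y)$ lies in $\Gh (\fS_{\cO} [1/E])$.
For $\kappa \in \Sigma$ and $t=u-\kappa (\pi )$,
its image under the map $\fS_{\cO} [1/E] \to L((t))$
given by $\kappa |_{W(k')}$ lies in
$\Gh (L[[t]])\, t^{\mu_{\kappa}}\, \Gh (L[[t]])$.
\item
For $\gamma \in G_{K'}$, the element
$Q_{\gamma} =Y^{-1} \rho (\gamma )\gamma (Y)$ lies in
$\Gh (A_{\mathrm{inf},\cO})$ and is congruent to $1$ modulo
$u\phi^{-1} ([\ve ]-1)$.
It equals $1$ if $\gamma$ fixes $K_{\infty}$.
\item
The reduction of $Y$ lies in
$\Gh \bigl( k((u))^{\mathrm{sep}} \otimes_{\F_p} \F \bigr)$.
\item
If $\gamma \in G_{K_{\infty}}$ and $\rho (\gamma )=c \rtimes \vartheta$,
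then $Y^{-1} c\, \vartheta (\gamma (Y)) \in \Gh (\fS_{\cO})$.
\end{enumerate}
\end{prop}

\begin{proof}
This restates known results in terms of matrices.
Kisin's tensor functor \cite[Theorem 1.2.1]{Kis} sends a lattice $\Lambda$
in a crystalline representation of $G_{K'}$ to a finite free
$\fS$-module $\fM (\Lambda )$ with an isomorphism
$\phi^* \fM (\Lambda )[1/E] \cong \fM (\Lambda )[1/E]$.
There is a $\phi$-equivariant identification
$\fM (\Lambda ) \otimes_{\fS} W(C^{\flat})=\Lambda \otimes W(C^{\flat})$,
under which $G_{K'} \cap G_{K_{\infty}}$ fixes $\fM (\Lambda )$.
Modulo $p$ it is defined over $k((u))^{\mathrm{sep}}$.
The relative position of $\phi^* \fM (\Lambda )$ and $\fM (\Lambda )$
along $E=0$ is given by the Hodge--Tate weights.
Moreover,
\[
 (\gamma -1)\fM (\Lambda ) \subset
 u\phi^{-1} ([\ve ]-1)\, \fM (\Lambda ) \otimes_{\fS} \Ainf
 \quad \textrm{for } \gamma \in G_{K'} ;
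\]
see \cite[Theorem 2.1.12]{Bar1}.
For every $p$, this inclusion also follows from \cite[Theorem 5.6]{BS},
by which $\fM (\Lambda )$ is the value on $(\fS ,(E))$ of
a prismatic $F$-crystal with \'etale realization $\Lambda$.
Indeed, the quotient of $\Ainf$ by $u\phi^{-1} ([\ve ]-1)$
is a prism over $\cO_{K'}$, and the two maps from $\fS$
given by $u \mapsto u$ and $u \mapsto \gamma (u)$ agree in it.

For representations $V$ of $\Gh$ over $\cO$, the functor
$V \mapsto \fM (V \circ \rho |_{G_{K'}})$ is exact
away from the closed points of $\operatorname{Spec} \fS_{\cO}$.
The resulting $\Gh$-torsor extends over these points by
\cite[Th\'eor\`eme 6.13]{CS}; see also \cite[\S 16]{Bar2}.
It is trivial by the theorems of Lang and Hensel.
A trivialization gives $Y$ such that
$\fM (V \circ \rho |_{G_{K'}})=Y(V \otimes_{\cO} \fS_{\cO})$ for all $V$,
and (1), (2), (3) follow.

For (4), take a closed embedding $\LG \subset GL(V)$.
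Since $\fM$ commutes with unramified base change,
the module $Y(V \otimes_{\cO} \fS_{\cO})$ is stable under
the diagonal action of $G_{K_{\infty}}$.
Hence $Y^{-1} \rho (\gamma )\gamma (Y)\vartheta^{-1}$ is an automorphism of
$V \otimes_{\cO} \fS_{\cO}$, which is the claim.
\end{proof}

Next we normalize $\rb$.
Let $P=MU$ be minimal among the $\Gamma$-stable standard parabolic subgroups
such that a conjugate of $\rb$ has image in $P(\kb ) \rtimes \Gamma$.
Here $M$ is the Levi factor containing $T$, and $U$ is the unipotent radical.
We replace $\rb$ by that conjugate.
Its projection to $M(\kb ) \rtimes \Gamma$ is the semisimplification $\rss$.
The next Lemma is known (compare \cite{Lin}).

\begin{lem}\label{tame}
After conjugation by $M(\kb )$, the image of $\rss$ normalizes $T$, and
$\rss |_{I_K} =\omega^a$ for some $a \in X_{(p)}$ with
$\pair{\alpha}{a} \notin \Z$ for every root $\alpha$ of $M$.
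\end{lem}

\begin{proof}
By the minimality of $P$, the image $\Delta$ of $\rss$
normalizes no proper parabolic subgroup of $M$.
By \cite{BT}, a nontrivial unipotent subgroup of $M_{\kb}$ lies in
the unipotent radical of a parabolic subgroup
that is stable under all automorphisms preserving the given subgroup.
So $\Delta$ normalizes no nontrivial unipotent subgroup of $M_{\kb}$.
In particular, $\rss$ kills wild inertia.
Thus $\rss (I_K)$ is generated by a semisimple element $s$,
which we conjugate into $T$.

The identity component $M_s$ of the centralizer of $s$ in $M$
is reductive and is normalized by $\Delta$.
Every automorphism of $M_s$ preserves a Borel subgroup
\cite[Theorem 7.2]{Ste}, and $\Delta$ is generated by $s$
and one further element.
So $\Delta$ normalizes a Borel subgroup of $M_s$,
whose unipotent radical must then be trivial.
Hence $M_s =T$, and both assertions follow.
\end{proof}

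Enlarging $L$ and conjugating $\rho$ by $\Gh (\cO )$,
we arrange that $\rb$ itself has this form,
and then choose $Y$ as in Proposition \ref{BK}.

We turn to galleries.
The group $\widetilde{W} =X \rtimes W$ acts on $X \otimes \mathbb{R}$.
The affine roots are the functions $\alpha +m$,
for roots $\alpha$ and $m \in \Z$.
Let $\cA$ be the alcove where $0<\alpha <1$ for all $\alpha >0$.
We choose representatives $\dot{w} \in \Gh (\Z )$ for $w \in W$,
with $\dot{1} =1$.
Given a variable $t$, and $x \in \widetilde{W}$ with linear part $w$, we put
\[
 \dot{x} =t^{-x(0)} \dot{w} =\dot{w}\, t^{x^{-1} (0)} ,
 \qquad U_{\alpha +m} (c)=U_{\alpha} (ct^m ),
\]
where $U_{\alpha}$ parametrizes the root group of $\alpha$.
Then $\dot{x}^{-1} U_{\beta} \dot{x} =U_{\beta \circ x}$
for every affine root $\beta$.
For a simple affine reflection $s$ with affine roots $\pm \beta$
and a ring $A$, let $\psi_s :SL_2 (A) \to \Gh (A[t^{\pm 1}])$
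be the homomorphism with root groups $U_{\pm \beta}$.

For a discrete valuation ring $D$ with uniformizer $t$,
let $\cI (D) \subset \Gh (D)$ be the inverse image of $B(D/t)$,
and let $\cI^+ (D)$ be the kernel of $\cI (D) \to T(D/t)$.
We use the following standard facts.
The group $\Gh (D[1/t])$ is generated by $\cI (D)$,
the elements $\dot{s}$, and the elements $\dot{o}$ with $o\cA =\cA$.
The latter normalize $\cI (D)$.
If $D$ has a coefficient field $D_0$, then $\psi_s (SL_2 (D_0 ))\cI (D)$
is a group, and $\psi_s$ identifies its quotient by $\cI (D)$
with $\mathbb{P}^1 (D_0 )$.

For each dominant $\mu \in X$, let $x$ be the shortest element of
$\widetilde{W}$ with $x(0)=\mu$, and fix a reduced expression
$x=s_1 \cdots s_{\ell}\, o$ with $o\cA =\cA$. We put
\[
 x_i =s_1 \cdots s_i , \qquad \xi_i =x_i ^{-1} (0)
 \qquad (0 \leq i \leq \ell ).
\]
A \emph{word of type $\mu$} over a ring $A$ is a product
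\[
 h=c_0 c_1 \cdots c_{\ell}\, \dot{o} \in \Gh (A[t^{\pm 1}]), \qquad
 c_0 \in \Gh (A), \quad c_i \in \psi_{s_i} (SL_2 (A)) \ \ (i \geq 1).
\]
Its \emph{partial products} are the elements $h_i =c_0 \cdots c_i$.

\begin{lem}\label{gallery}
Let $\mu$ be dominant.
\begin{enumerate}
\item
If $n \in \cI^+ (D)$ and $\dot{x}^{-1} n\dot{x} \in \Gh (D)$,
then $\dot{x}_i ^{-1} n\dot{x}_i \in \cI^+ (D)$ for all $i$.
\item
For every $d \in \Gh (L[[t]])$, there is a word $h$ of type $\mu$ over $\cO$
such that $h_i \in d\dot{x}_i \cI (L[[t]])$ for all $i$.
In particular, $h \in d\dot{x} \cI (L[[t]])$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $n=n_- n_0 n_+$ be the Iwahori factorization.
Since $\mu$ is dominant, $t^{\mu} n_0 n_+ t^{-\mu}$ is integral.
Hence so is $t^{\mu} n_- t^{-\mu}$.
Therefore $n$ is a product of an element of the kernel of $T(D) \to T(D/t)$
and of elements of groups $U_{\beta} (D)$,
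where $\beta >0$ on $\cA$ and $\beta (\mu ) \geq 0$.
If such a $\beta$ were negative on $x\cA$, then $\beta (\mu )=0$,
and $s_{\beta} x$ would be a shorter element sending $0$ to $\mu$.
So $\beta$ is positive at both ends of the minimal gallery $(x_i \cA )_i$,
and hence on each $x_i \cA$. This gives (1).

(2) Write $\cI =\cI (L[[t]])$.
Since $\Gh (L)=\Gh (\cO )B(L)$, we can take $c_0 \in \Gh (\cO ) \cap d\cI$.
Suppose that $h_{i-1} =d\dot{x}_{i-1} \iota$ with $\iota \in \cI$.
The coset $\iota^{-1} \dot{s}_i \cI$ is a point of $\mathbb{P}^1 (L)$,
on which $SL_2 (\cO )$ acts transitively.
So this coset contains an element $c_i$ of $\psi_{s_i} (SL_2 (\cO ))$,
and then $h_{i-1} c_i \in d\dot{x}_i \cI$.
\end{proof}

The last Lemma of this section is a form of the well-known comparison
between the Bruhat order and $\uparrow$ (see \cite[\S 2]{BGK}).

\begin{lem}\label{fold}
Let $x'$ be obtained from $x=s_1 \cdots s_{\ell}\, o$
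by deleting some of the letters $s_i$.
Then $x'(0)^+ \leq \mu$.
If $\xi_i \equiv \xi_{i-1} \bmod pX$ for every deleted $s_i$,
then $x'(0)^+ \uparrow \mu$.
\end{lem}

\begin{proof}
Put $N=1$ for the first claim and $N=p$ for the second.
Define $\uparrow_N$ like $\uparrow$, with $N$ in place of $p$,
so that $\uparrow_1$ is $\leq$.
We call the hyperplanes $\alpha =mN$, for $m \in \Z$, the $N$-walls.

Let $H_i$ be the wall between $x_{i-1} \cA$ and $x_i \cA$,
and let $\beta =\alpha +m$ be an affine root of $s_i$.
Then $\xi_i -\xi_{i-1} =-\beta (\xi_{i-1})\alpha^{\vee}$.
Also $H_i$ is the zero set of $\beta \circ x_{i-1}^{-1}$,
whose constant term is $\beta (\xi_{i-1})$.
We have $\alpha^{\vee} \notin pX$, by assumption if $p=2$,
and by $\pair{\alpha}{\alpha^{\vee}} =2$ otherwise.
So $H_i$ is an $N$-wall whenever $s_i$ is deleted.

Let $i_1 <\cdots <i_q$ be the deleted indices.
Then $x'=s_{H_{i_1}} \cdots s_{H_{i_q}} x$.
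The reflections in the $N$-walls generate a Coxeter group
with base alcove $N\cA$.
Let $v$ be its element such that $x\cA \subset v(N\cA )$.
The $N$-walls among $H_1 ,\ldots ,H_{\ell}$ are, in this order,
the walls crossed by a minimal gallery from $N\cA$ to $v(N\cA )$.
So $v'=s_{H_{i_1}} \cdots s_{H_{i_q}} v$ is a subword of
a reduced expression of $v$, and $v' \leq v$ in the Bruhat order.
Thus we can pass from $v$ to $v'$ by reflections,
each in an $N$-wall that separates $N\cA$ from the current alcove.
Now $\mu$ lies in the closure of $v(N\cA )$, and $x'(0)=v'v^{-1} \mu$.
So it is enough to prove that, for any root $\alpha$ and $\nu \in X$,
\[
 0 \leq mN \leq \pair{\alpha}{\nu}, \quad
 \lambda =\nu -(\pair{\alpha}{\nu} -mN)\alpha^{\vee}
 \quad \Longrightarrow \quad \lambda^+ \uparrow_N \nu^+ .
\]

We make two observations on an arbitrary $\nu' \in X$.
First, $\nu' \uparrow_N (\nu')^+$, by a chain of simple reflections.
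Second, $\nu' -N\alpha^{\vee} \uparrow_N \nu'$ for $\alpha >0$:
subtract $m'\alpha^{\vee}$ and then $(N-m')\alpha^{\vee}$,
where $0 \leq m'<N$ and $m' \equiv \pair{\alpha}{\nu'} \bmod N$.
Conjugating by $W$, we may suppose that $\lambda$ is dominant.
If $\alpha >0$, then $\lambda \uparrow_N \nu \uparrow_N \nu^+$.
If $\alpha <0$, then
$\lambda =s_{\alpha} \nu -mN(-\alpha )^{\vee}
\uparrow_N s_{\alpha} \nu \uparrow_N \nu^+$.
\end{proof}

\section{The Galois action in characteristic zero}
The polynomial $Z^p -\pi$ is irreducible over
the maximal tame extension of $K$.
So we can fix an element $g$ of the wild inertia group
that moves $\pi^{1/p}$.
We take $\ve =g(\pi^{\flat})/\pi^{\flat}$ as our generator of $\Z_p (1)$,
and put $Q=Q_g$.

For $j \in \Z$, we define a ring homomorphism
\[
 r_j :W(C^{\flat})_{\cO} \to C^{\flat} ;\quad
 c \otimes c' \mapsto \overline{c} \cdot (\overline{c'})^{p^{-j}} ,
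\]
and put $Y_j =r_j (Y)$ and $\rb_j =r_j \circ \rho$. Thus $\rb_0 =\rb$.
The map $r_j$ commutes with $I_K$, and
$r_j \circ \phi =\phi \circ r_{j+1}$,
where $\phi$ is the $p$-th power map on $C^{\flat}$. Hence
\begin{equation}\label{frob}
 \phi (Y_{j+1})=Y_j \, r_j (b).
\end{equation}

For each dominant character $\chi$ of $T$, we fix a $\Gh$-stable
$\Z$-lattice $V_{\chi}$ in the irreducible representation
of highest weight $\chi$ over $\mathbb{Q}$,
and a generator $v_{\chi}$ of its highest weight space.

\begin{defn}\label{exponent}
Fix $j$. An element $Z \in \Gh (C^{\flat})$ has exponent $\xi \in X$ if,
for every dominant $\chi$, the element $Z^{-1} \rb_j (g)g(Z)$
acts on $V_{\chi}$ as $1+(\ve -1)\Theta$, where
\[
 \Theta \in \End (V_{\chi}) \otimes \cO^{\flat} , \qquad
 \Theta v_{\chi} \equiv \pair{\chi}{\xi} v_{\chi} \bmod \fm .
\]
\end{defn}

\begin{prop}\label{words}
Let $0 \leq j<f$, and let $\kappa_1 ,\ldots ,\kappa_e$ be
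the elements of $\Sigma_j$ in any order.
There are words $h^{(1)} ,\ldots ,h^{(e)}$ over $\kb$ in the variable $u$,
of types $\mu_{\kappa_1} ,\ldots ,\mu_{\kappa_e}$,
with the following properties.
\begin{enumerate}
\item
$Y_j \in \phi (Y_{j+1})\, h^{(1)} \cdots h^{(e)}\, \Gh (\cO^{\flat})$.
\item
For each $i$, the element $\phi (Y_{j+1})h^{(1)} _i$ has exponent $\xi_i$,
where the $\xi_i$ are those attached to $\mu_{\kappa_1}$.
\end{enumerate}
\end{prop}

\begin{proof}
The embeddings in $\Sigma_j$ restrict to the same map $W(k') \to \cO$.
It defines a factor $\cO [[u]]$ of $\fS_{\cO}$ and a factor
$R=\Ainf \otimes_{W(k')} \cO$ of $A_{\mathrm{inf},\cO}$,
and $r_j$ factors through them.
We keep the names $b$, $Q$, $\phi (Q)$ and $E$ for the images in these factors.
Put $t_m =u-\kappa_m (\pi )$, so that $E=t_1 \cdots t_e$.

We construct words $\widetilde{h}^{(m)}$ over $\cO$ in the variables $t_m$,
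by induction on $m$.
A word in $t_m$ lies in $\Gh (L[[t_{m'}]])$ for all $m' \neq m$.
So by Proposition \ref{BK}(1) we can write
\[
 \bigl( \widetilde{h}^{(1)} \cdots \widetilde{h}^{(m-1)} \bigr)^{-1} b^{-1}
 =d\dot{x} d', \qquad d,d' \in \Gh (L[[t_m ]]),
\]
where $x$ is attached to $\mu_{\kappa_m}$.
Let $\widetilde{h}^{(m)}$ be the word that
Lemma \ref{gallery}(2) gives for $d$.
At the end, the element
$(\widetilde{h}^{(1)} \cdots \widetilde{h}^{(e)})^{-1} b^{-1}$ of
$\Gh (\cO [[u]][1/E])$ lies in $\Gh (L[[t_m ]])$ for every $m$.
The $t_m$ are distinct primes of the factorial ring $\cO [[u]]$,
so this element lies in $\Gh (\cO [[u]])$.
We put $h^{(m)} =r_j (\widetilde{h}^{(m)})$.
Since $r_j (t_m )=u$, these are words in $u$,
and (1) follows from \eqref{frob}.

For (2), we write $t=t_1$ and $\widetilde{h} =\widetilde{h}^{(1)}$, and
keep the decomposition $b^{-1} =d\dot{x} d'$ of the first step.
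Since $t$ divides $E$, which divides $[\ve ]-1$, we can put
\[
 z=u([\ve ]-1)/t \in R .
\]
Then $g(t)=t(1+z)$ and $r_j (z)=\ve -1$.
Let $\widehat{R}$ be the $t$-adic completion of $R[1/p]$.

\begin{lem}\label{ring}
The element $1+z$ is a unit of $R$.
The ring $\widehat{R}$ is a finite product of discrete valuation rings
with uniformizer $t$, and $z$ is a unit of $\widehat{R}$.
The maps $R/t^m \to \widehat{R} /t^m$ are injective for all $m \geq 1$.
\end{lem}

\begin{proof}
The ring $R$ is finite free over the local domain $\Ainf$.
So $t$, which divides $E$, is not a zero divisor,
and $u$ lies in the Jacobson radical.
The element $([\ve ]-1)/\phi^{-1} ([\ve ]-1)$ generates $E\Ainf$, so
\[
 z=u \cdot \phi^{-1} ([\ve ]-1) \cdot t_2 \cdots t_e \cdot (\textrm{a unit}).
\]
Thus $1+z$ is a unit.
We have $R/t=\cO_C \otimes_{\cO_{K'} ,\kappa_1} \cO$.
This ring has no $p$-torsion, and becomes a finite product of
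copies of $C$ when $p$ is inverted.
This gives the structure of $\widehat{R}$ and the injectivity.
Modulo $t$, the factors of $z$ become $\pi$, $\zeta_p -1$
for a primitive $p$-th root of unity $\zeta_p$, and
$\kappa_1 (\pi )-\kappa_m (\pi )$ for $m \geq 2$.
All of them are units in $(R/t)[1/p]$.
\end{proof}

By this Lemma, $g$ acts on $R[1/t]$ and on $\widehat{R}$.
We define $\cI (\widehat{R})$ and $\cI^+ (\widehat{R})$ factor by factor.
The ring $\widehat{R}$ is an $L[[t]]$-algebra, and
$g(c) \equiv c \bmod t$ for $c \in L[[t]]$.
Proposition \ref{BK}(2) and the definitions of $b$ and $Q$ give
\begin{equation}\label{phiQ}
 \phi (Q) \equiv 1 \bmod tzR, \qquad b\, \phi (Q)\, g(b)^{-1} =Q .
\end{equation}
Put $n=d^{-1} \phi (Q)g(d) \in \Gh (\widehat{R})$.
By \eqref{phiQ}, we have $n \equiv 1 \bmod t$ and
\[
 \dot{x}^{-1} n\, g(\dot{x})=d'Q\, g(d')^{-1} \in \Gh (\widehat{R}).
\]
For every $y \in \widetilde{W}$ we have
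$g(\dot{y})=\dot{y}\, (1+z)^{y^{-1} (0)}$,
and the last factor lies in $T(R)$.
So $\dot{x}^{-1} n\dot{x} \in \Gh (\widehat{R})$,
and Lemma \ref{gallery}(1) shows that
\[
 \dot{x}_i ^{-1} n\, g(\dot{x}_i ) \in
 \cI^+ (\widehat{R})\, (1+z)^{\xi_i} .
\]
Now put
$\widetilde{Q}_i =\widetilde{h}_i ^{-1} \phi (Q)g(\widetilde{h}_i )$.
We have $\widetilde{h}_i =d\dot{x}_i \iota$ with $\iota \in \cI (L[[t]])$,
and $g(\iota ) \equiv \iota \bmod t$. Therefore
\begin{equation}\label{generic}
 \widetilde{Q}_i \in \cI^+ (\widehat{R})\, (1+z)^{\xi_i} .
\end{equation}

On the other hand, $\widetilde{h}_i \in \Gh (\cO [t^{\pm 1}])$
and $g(t)=t(1+z)$, so
$g(\widetilde{h}_i ) \equiv \widetilde{h}_i \bmod zR[1/t]$.
With \eqref{phiQ}, this shows that $\widetilde{Q}_i$ acts on $V_{\chi}$ as
$1+z\widetilde{\Theta}$, where $\widetilde{\Theta}$ has entries in $R[1/t]$.
Since $z$ is a unit of $\widehat{R}$, the images of these entries
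lie in $\widehat{R}$ by \eqref{generic}.
By the injectivity in Lemma \ref{ring}, the entries lie in $R$.
In the same way, \eqref{generic} gives
\[
 \widetilde{\Theta} v_{\chi} \equiv
 \frac{(1+z)^{\pair{\chi}{\xi_i}} -1}{z}\, v_{\chi} \bmod tR ,
\]
and the scalar on the right is congruent to $\pair{\chi}{\xi_i}$ modulo $z$.
Finally, for $Z=\phi (Y_{j+1})h^{(1)} _i$ we have
$Z^{-1} \rb_j (g)g(Z)=r_j (\widetilde{Q}_i )$.
As $r_j (t)=u$ and $r_j (z)=\ve -1$ lie in $\fm$, we obtain (2).
\end{proof}

\section{The Galois action in characteristic $p$}
We now read the inertial type of $\rss$ from the words
of Proposition \ref{words}.
Let $S$ be as in the Theorem.

\begin{prop}\label{points}
There are $a_0 ,\ldots ,a_f \in X_{(p)}$, $w \in W$ and
$\nu_{\kappa} \in X$ for $\kappa \in \Sigma$
with the following properties.
\begin{enumerate}
\item
$\rss |_{I_K} =\omega^{a_0}$ and $a_0 =w\vartheta (a_f )$.
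\item
$a_j -pa_{j+1} =\sum_{\kappa \in \Sigma_j} \nu_{\kappa}$
for $0 \leq j<f$.
\item
$\nu_{\kappa}^+ \leq \mu_{\kappa}$ for all $\kappa$, and
$\nu_{\kappa}^+ \uparrow \mu_{\kappa}$ for $\kappa \in S$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cK \subset \cK^{\mathrm{t}} \subset C^{\flat}$ be
the maximal unramified and the maximal tame extension of $k((u))$.
We fix compatible roots $u^{1/m} \in \cK^{\mathrm{t}}$ for $p \nmid m$.
By the theory of the field of norms,
$I_{\infty} =I_K \cap G_{K_{\infty}}$ is the Galois group of
$k((u))^{\mathrm{sep}}$ over $\cK$, and it acts on $u^{1/m}$
through $\omega^{1/m}$.
Since $g$ is in wild inertia, it fixes $\kb$, and
$g(u^a )=\ve^a u^a$ for $a \in \Z_{(p)}$.
Expanding in powers of $u$, we get
\begin{equation}\label{small}
 g(c) \equiv c \bmod (\ve -1)\fm
 \quad \textrm{for } c \in \cO_{\cK^{\mathrm{t}}} .
\end{equation}

We use the notation of section 1 with $t=u$, and write $\cI =\cI (\cO_{\cK})$.
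The formula for $\dot{y}$ makes sense for all $y \in X_{(p)} \rtimes W$.
Let $M_1$ be the kernel of $M(\cO_{\cK^{\mathrm{t}}}) \to M(\kb )$,
and consider the group
\[
 J=U(C^{\flat})M_1 .
\]
We say that $Z \in \Gh (C^{\flat})$ has \emph{position}
$y \in X_{(p)} \rtimes W$ if
\[
 Z \in J\dot{y} \cI \quad \textrm{and} \quad
 \pair{\alpha}{y(0)} \notin \Z \textrm{ for every root } \alpha
 \textrm{ of } M .
\]
The second condition depends only on the coset $y\widetilde{W}$.

Every character $\chi$ of $T$ is an extremal weight of one of
the lattices fixed in section 2.
Let $f_{\chi} \in \Z [\Gh ]$ be the diagonal matrix coefficient
on this weight space, which has rank one.
Then $f_{\chi} (1)=1$, and
\begin{equation}\label{minor}
\begin{gathered}
 f_{\chi} (cZc')=\chi (c)f_{\chi} (Z)\chi (c'), \qquad
 f_{\chi} (\dot{w}^{-1} Z\dot{w})=f_{w\chi} (Z), \\
 f_{\chi} (nm)=f_{\chi} (m)
\end{gathered}
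\end{equation}
for $c,c' \in T$, $Z \in \Gh$, $n \in U$ and $m \in M$.
In particular, $f_{\chi} (J) \subset 1+\fm$.

\begin{lem}\label{iwasawa}
\begin{enumerate}
\item
The sets $Ju^{-a} \Gh (\cO^{\flat})$ for $a \in X_{(p)}$ are disjoint.
We write $a(Z)=a$ for $Z$ in such a set.
If $Z$ has position $y$, then $a(Z)=y(0)$.
\item
If $Z$ has position $y$ and $c \in \psi_s (SL_2 (\kb ))$,
then $Zc$ has position $y$ or $ys$.
\item
If $Z$ has position $y$, then every element of $Z\Gh (\cK )$
has a position in $y\widetilde{W}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Suppose that $u^{a'} nu^{-a} \in \Gh (\cO^{\flat})$ with $n \in J$.
Applying $f_{\chi}$, we get $\pair{\chi}{a'-a} \geq 0$
for every character $\chi$. So $a=a'$. The last claim is clear.

(2) Let $\pm \beta$ be the affine roots of $s$, with $\beta =\alpha +m$.
Each of the groups $U_{\pm \beta} (\kb )$ has two orbits on
$\mathbb{P}^1 (\kb )$, represented by $1$ and $\dot{s}$.
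So, for either sign,
\[
 \cI c \subset U_{\pm \beta} (\kb )\, \{ 1,\dot{s} \}\, \cI .
\]
It suffices to show that $\dot{y} U_{\pm \beta} (\kb )\dot{y}^{-1} \subset J$
for one sign.
If $w$ is the linear part of $y$, these two groups are
$U_{\pm w\alpha} (\kb u^{\pm q})$, where $q=m-\pair{w\alpha}{y(0)}$.
If $w\alpha$ is not a root of $M$, one of them lies in $U(C^{\flat})$.
If $w\alpha$ is a root of $M$, then $q \neq 0$,
and one of them lies in $M_1$.

(3) Right multiplication by $\cI$ keeps the position $y$,
and right multiplication by $\dot{o}$ changes it to $yo$.
These elements and the $\dot{s}$ generate $\Gh (\cK )$, so (2) gives (3).
\end{proof}

\begin{lem}\label{base}
Every $Y_j$ has a position, and $\rss |_{I_K} =\omega^{a(Y_0 )}$.
\end{lem}

\begin{proof}
The homomorphism $\rb_j |_{I_K}$ is a Frobenius twist of $\rb |_{I_K}$.
By Lemma \ref{tame}, it takes values in $P(\kb )$,
and its projection to $M$ is $\omega^a$ for some $a$
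with $\pair{\alpha}{a} \notin \Z$ for all roots $\alpha$ of $M$.
By Proposition \ref{BK}, we have $Y_j \in \Gh (k((u))^{\mathrm{sep}})$ and
$\rb_j (\gamma )\gamma (Y_j )=Y_j$ for $\gamma \in I_{\infty}$.
So the coset $PY_j$ is a $\cK$-rational point of $P \backslash \Gh$,
and it lifts to $\Gh (\cK )$.
Thus $Y_j \in nm\Gh (\cK )$, where $n$ and $m$ are points of $U$ and $M$
over $k((u))^{\mathrm{sep}}$.
Projecting to $M$, we find
$\omega^a (\gamma )\gamma (m)=m$ for $\gamma \in I_{\infty}$.
This means that $u^a m \in M(\cK )$.
Hence $Y_j \in nu^{-a} \Gh (\cK )$.
The element $nu^{-a}$ has the translation by $a$ as a position.
By Lemma \ref{iwasawa}(3), $Y_j$ has a position, and $a(Y_j ) \in a+X$.
The case $j=0$ gives the second claim.
\end{proof}

\begin{lem}\label{compare}
If $Z$ has position $y$ and exponent $\xi$, then
$\xi \equiv y^{-1} (0) \bmod pX_{(p)}$.
\end{lem}

\begin{proof}
Let $\iota \in \cI$.
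By \eqref{small}, replacing $Z$ by $Z\iota$ replaces the operator $\Theta$
of Definition \ref{exponent} by an integral operator congruent to
$\iota^{-1} \Theta \iota$ modulo $\fm$.
Since $\iota$ preserves the line of $v_{\chi}$ modulo $\fm$,
the element $Z\iota$ still has exponent $\xi$.
So we may suppose that $Z=n\dot{y}$ with $n \in J$.

Write $\dot{y} =\dot{w} u^{\theta}$ with $\theta =y^{-1} (0)$,
and put $n'=n^{-1} \rb_j (g)g(n)$. Then
\[
 Z^{-1} \rb_j (g)g(Z)=
 u^{-\theta} \dot{w}^{-1} n'\dot{w} u^{\theta} \ve^{\theta} .
\]
We have $\rb_j (g) \in U(\kb )$, because $\rss$ is tame.
So $n' \in P(C^{\flat})$, and its projection to $M$ is $m^{-1} g(m)$,
where $m \in M_1$ is the projection of $n$.
By \eqref{small}, $m^{-1} g(m) \equiv 1 \bmod (\ve -1)\fm$.
Now \eqref{minor} gives
\[
 f_{\chi} \bigl( Z^{-1} \rb_j (g)g(Z) \bigr)
 =f_{w\chi} (n')\, \ve^{\pair{\chi}{\theta}}
 \equiv 1+\pair{\chi}{\theta} (\ve -1) \bmod (\ve -1)\fm .
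\]
For dominant $\chi$, Definition \ref{exponent} says that the left side is
congruent to $1+\pair{\chi}{\xi} (\ve -1)$.
So $\pair{\chi}{\xi} \equiv \pair{\chi}{\theta} \bmod p$.
The dominant characters generate the character group, and the claim follows.
\end{proof}

We put $a_j =a(Y_j )$ and prove the three assertions.

Choose $\gamma \in G_{K_{\infty}}$ that induces
the $p^f$-th power map on $\kb$, and write
$\rho (\gamma )=c \rtimes \vartheta$.
We have $r_0 \circ \gamma =\gamma \circ r_f$.
So Proposition \ref{BK}(4) gives
\[
 \overline{c}\, \vartheta (\gamma (Y_f )) \in Y_0 \Gh (\cO^{\flat}).
\]
Both $\gamma$ and $\vartheta$ preserve $J$ and $\Gh (\cO^{\flat})$,
and $\gamma (u^{-a_f}) \in u^{-a_f} T(\kb )$.
By Lemma \ref{tame}, $\overline{c}$ is the product of an element of $U(\kb )$
and an element of $M(\kb )$ that normalizes $T$.
The latter also normalizes $J$; let $w$ be its class in $W$.
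Then Lemma \ref{iwasawa}(1) gives $a_0 =w\vartheta (a_f )$.
With Lemma \ref{base}, this proves (1).

Next we describe the effect of a word.
Let $Z$ have a position, and let $h$ be a word of type $\mu$ over $\kb$.
By Lemma \ref{iwasawa}, $Zh_0$ has a position $y_0$ with $y_0 (0)=a(Z)$,
and we can choose positions $y_i$ of $Zh_i$ successively so that
$y_i =y_{i-1} s_i$ or $y_i =y_{i-1}$.
Then $Zh$ has position $y_0 x'$, where $x'$ is obtained from $x$
by deleting the letters $s_i$ with $y_i =y_{i-1}$.
Therefore
\[
 \nu =a(Zh)-a(Z)=y_0 (x'(0))-y_0 (0)
\]
is $W$-conjugate to $x'(0)$, and $\nu^+ \leq \mu$ by Lemma \ref{fold}.
Suppose in addition that $Zh_i$ has exponent $\xi_i$ for all $i$.
Then $y_i =y_{i-1}$ implies $\xi_i \equiv \xi_{i-1} \bmod pX$
by Lemma \ref{compare}.
In this case Lemma \ref{fold} gives $\nu^+ \uparrow \mu$.

Now fix $0 \leq j<f$, order $\Sigma_j$ so that $\kappa_1 \in S$,
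and take the words of Proposition \ref{words}. Put
\[
 Z_m =\phi (Y_{j+1})\, h^{(1)} \cdots h^{(m)} \qquad (0 \leq m \leq e).
\]
By \eqref{frob}, all $Z_m$ lie in $Y_j \Gh (\cK )$, so they have positions.
We have $a(Z_0 )=pa_{j+1}$, because $\phi (J) \subset J$,
and $a(Z_e )=a_j$ by Proposition \ref{words}(1).
So (2) holds with $\nu_{\kappa_m} =a(Z_m )-a(Z_{m-1})$.
The preceding paragraph and Proposition \ref{words}(2) give (3).
\end{proof}

\section{Main theorem}
To state the application to Serre weights,
suppose that some $\eta \in X$ pairs to $1$ with every simple root, and fix it.
By a Serre weight we mean a tuple $\sigma =(\sigma_j )_{0 \leq j<f}$ in $X$
with $0 \leq \pair{\alpha}{\sigma_j} \leq p-1$ for all simple roots $\alpha$.
For $GL_n$, we take $\eta =(n-1,\ldots ,1,0)$,
and these tuples are the highest weights of
the irreducible $\kb$-representations of $GL_n (k)$.

\begin{defn}
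Let $\overline{r} :G_K \to \LG (\kb )$ be an $L$-parameter.
The set $W^{\mathrm{cris}} (\overline{r})$ consists of the Serre weights $\sigma$
such that, for some choice of $S$, there is a crystalline lift of $\overline{r}$
with $\mu_{\kappa} =\sigma_j +\eta$ for $\kappa \in S \cap \Sigma_j$
and $\mu_{\kappa} =\eta$ for $\kappa \notin S$.
The set $W^{\mathrm{expl}} (\overline{r})$ consists of the Serre weights $\sigma$
such that
\[
 \overline{r}^{\mathrm{ss}} |_{I_K} \cong
 \tau \Biggl( \sum_{j=0}^{f-1} p^j (\lambda_j +\delta_j ),\ w \Biggr)
\]
for some $w \in W$ and $\lambda_j ,\delta_j \in X$ with
$\lambda_j ^+ \uparrow \sigma_j +\eta$ and $\delta_j ^+ \leq (e-1)\eta$.
\end{defn}

\begin{thm}
Let $K$ be any $p$-adic field.
If $p=2$, assume that no coroot of $\Gh$ lies in $2X$.
\begin{enumerate}
\item
Let $\rho$ be a crystalline $L$-parameter of Hodge type
$(\mu_{\kappa})_{\kappa \in \Sigma}$, and let $S \subset \Sigma$
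contain exactly one element of each $\Sigma_j$.
There are $w \in W$ and $\nu_{\kappa} \in X$ such that
\[
 \rss |_{I_K} \cong
 \tau \Biggl( \sum_{j=0}^{f-1} p^j
 \sum_{\kappa \in \Sigma_j} \nu_{\kappa} ,\ w \Biggr) ,
\]
where $\nu_{\kappa}^+ \uparrow \mu_{\kappa}$ for $\kappa \in S$, and
$\nu_{\kappa}^+ \leq \mu_{\kappa}$ for $\kappa \notin S$.
\item
If $\eta$ exists, then
$W^{\mathrm{cris}} (\overline{r}) \subset W^{\mathrm{expl}} (\overline{r})$
for every $L$-parameter $\overline{r} :G_K \to \LG (\kb )$.
\end{enumerate}
\end{thm}

\begin{proof}
Take $a_j$, $w$ and $\nu_{\kappa}$ from Proposition \ref{points}. Then
\[
 \sum_{j=0}^{f-1} p^j \sum_{\kappa \in \Sigma_j} \nu_{\kappa}
 =a_0 -p^f a_f =\bigl( 1-p^f (w\vartheta )^{-1} \bigr) a_0 ,
\]
and $\rss |_{I_K} =\omega^{a_0}$. This is (1).

For (2), apply (1) to a lift of weight $\sigma$.
Let $\lambda_j =\nu_{\kappa}$ for $\kappa \in S \cap \Sigma_j$,
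and let $\delta_j$ be the sum of the other $e-1$ elements $\nu_{\kappa}$
with $\kappa \in \Sigma_j$.
Every $W$-conjugate of each of these $e-1$ elements is $\leq \eta$,
so $\delta_j ^+ \leq (e-1)\eta$.
\end{proof}

\end{document}
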